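\documentclass[11pt]{article}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amsthm,amssymb}
\usepackage{enumerate}
\usepackage[margin=27mm]{geometry}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{proposition}[theorem]{Proposition}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb{R}}
\newcommand{\dd}{\mathop{}\!\mathrm d}
\newcommand{\cH}{\mathcal H}
\newcommand{\cP}{\mathcal P}
\newcommand{\eps}{\varepsilon}
\newcommand{\arccosh}{\operatorname{arccosh}}
\newcommand{\dist}{\operatorname{dist}}

\begin{document}

\title{Counterexamples to Jerison's Two Hyperplane Conjecture}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We disprove Jerison's two hyperplane conjecture, even with a constant depending on the dimension. Let $n\ge3000$, let $\eps>0$ be small, and consider the centrally symmetric convex domain
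\[
\Omega_\eps=\{(x,y)\in\R^2\times\R^{n-2}:\ |x|+|y|/\eps<1\}.
\]
If a hypersurface of least area bisects the volume of $\Omega_\eps$, then no two caps cut off by parallel hyperplanes at opposite ends of $\Omega_\eps$, however small, lie on different sides of it. In every sufficiently large dimension we also construct a symmetric convex domain in which one side of each least-area bisector has the whole domain as its convex hull.
\end{abstract}

\section{Introduction and main results}

Let $\Omega\subset\R^n$ be a bounded convex domain, and let $P(E;\Omega)$ be the perimeter of a set $E$ relative to $\Omega$. We study the minimizers of
\begin{equation}\label{eq:problem}
\min\left\{P(E;\Omega):\ E\subset\Omega,\ |E|=\tfrac12|\Omega|\right\}.
\end{equation}
The sets $E$ and $\Omega\setminus E$ are the two \emph{phases} of a minimizer. Inclusions involving them are understood up to null sets. For a linear function $\ell\ne0$, two nonempty sets of the form $\Omega\cap\{\ell>t_+\}$ and $\Omega\cap\{\ell<t_-\}$ are called \emph{opposite caps}.

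Jerison's two hyperplane conjecture (\cite[Section~6]{Jerison}) asserts that the interface between the phases is trapped between parallel hyperplanes. That is, if $\Omega=-\Omega$ and $E$ is a minimizer of \eqref{eq:problem}, then there should be a half-space $H$ with
\begin{equation}\label{eq:THC}
H\cap\Omega\subset E,\qquad (-H)\cap\Omega\subset\Omega\setminus E,\qquad |H\cap\Omega|\ge b\,|\Omega|,
\end{equation}
where $b>0$ depends at most on $n$. In the strongest form of the conjecture, $b$ is an absolute constant. A much weaker, qualitative consequence of \eqref{eq:THC} is that neither phase has $\Omega$ as its convex hull.

The conjecture was proposed as the large-scale starting point of an approach to the hot spots conjecture by Lipschitz bounds on level sets. E.~Milman showed (see \cite{Jerison}) that its dimension-free form implies the conjecture of Kannan, Lov\'asz and Simonovits \cite{KLS}. A hyperplane solves \eqref{eq:problem} in the ball (\cite{BS}) and in the cube (\cite{Hadwiger}). Sternberg and Zumbrun (\cite{SZ}) proved that the interface is connected in strictly convex domains. For log-concave densities on the whole space, other behavior is known. Certain bounded intervals are isoperimetric for $e^{-|x|}$ on the line (\cite{RCBM}). Kolesnikov and Zhdanov (\cite{KZ}) found numerically that $e^{-|x|^\beta}$, $1\le\beta<2$, has bounded isoperimetric sets in the plane at some volume fractions. Jerison records these examples in \cite[Section~2]{Jerison}, and contrasts them with bounded convex domains, where an isoperimetric set is never relatively compact. To our knowledge, no form of \eqref{eq:THC} has been proved or disproved in the literature for general symmetric convex domains of dimension $n\ge3$.

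We write $D_R\subset\R^2$ for the open disc of radius $R$ about the origin, and $(r,\vartheta)$ for polar coordinates. For a probability density $w$ on $D_R$, put
\[
P_w(A)=\int_{D_R\cap\partial^*A}w\dd\cH^1,\qquad
I_w(v)=\inf\Big\{P_w(A):\ \int_Aw=v\Big\}.
\]
A \emph{$w$-minimizer} is a set of mass $\frac12$ attaining $I_w(\frac12)$.

A short computation shows that a conical point of the density makes the flat interface unstable. Let $w=w(r)$ be positive, nonincreasing and of class $C^1$ on $[0,R)$, with $w'(0)<0$. Choose $a,c_0>0$ with $w'\le-c_0$ on $[0,2a]$. Take nonzero functions $f_0,f_1\ge0$ in $C_c^\infty(-R,R)$ with disjoint supports and $f_0=1$ on $[-a,a]$. For small $\delta>0$, the intermediate value theorem gives a number $c_\delta>0$, bounded as $\delta\to0$, such that
\[
A_\delta=\{x\in D_R:\ x_2>\delta f(x_1)\},\qquad f=f_0-c_\delta f_1,
\]
has mass $\frac12$. Since $w$ is nonincreasing,
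\begin{align*}
P_w(A_\delta)&=\int_{-R}^R w\Big(\sqrt{t^2+\delta^2f^2}\Big)\sqrt{1+\delta^2f'^2}\dd t\\
&\le2\int_0^Rw\dd r-c_0\int_{-a}^a\Big(\sqrt{t^2+\delta^2}-|t|\Big)\dd t+O(\delta^2)\\
&=2\int_0^Rw\dd r-c_0\,\delta^2\log\frac1\delta+O(\delta^2).
\end{align*}
The constants depend only on the restriction of $w$ to an interval $[0,r_1]$, which we may fix in advance. This proves the following statement.

\begin{proposition}\label{prop:diameter}
For $w$ as above there is $c_1>0$ such that
\begin{equation}\label{eq:gap}
I_w(\tfrac12)\le2\int_0^Rw\dd r-c_1.
\end{equation}
In particular, a half-disc is not a $w$-minimizer. The same $c_1$ works for all such densities that are close to $w$ in $C^1[0,r_1]$.
\end{proposition}

The interface therefore bends around the conical point. Densities of this kind arise as marginals of symmetric convex domains, which leads us to ask:

\begin{quote}
Can the interface bend so far that it closes up, and no longer separates any extreme point of the domain from its antipode?
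\end{quote}

It can. Our first result shows that \eqref{eq:THC} fails on a single domain, for every minimizer and every $b>0$.

\begin{theorem}\label{thm:main}
Let $n\ge3000$. For all sufficiently small $\eps>0$, no minimizer of \eqref{eq:problem} in
\[
\Omega_\eps=\{(x,y)\in\R^2\times\R^{n-2}:\ |x|+|y|/\eps<1\}
\]
admits two opposite caps contained in different phases.
\end{theorem}

Smoothness and strict convexity do not restore the conjecture.

\begin{corollary}\label{cor:smooth}
Let $n\ge3000$ and $b>0$. There is a bounded symmetric convex domain in $\R^n$, with real-analytic boundary and positive principal curvatures, in which no minimizer of \eqref{eq:problem} satisfies \eqref{eq:THC}.
\end{corollary}

The qualitative statement about convex hulls is false as well.

\begin{theorem}\label{thm:hull}
For every sufficiently large $n$ there is a bounded symmetric convex domain $\Omega_*\subset\R^n$ with the following property. For every minimizer of \eqref{eq:problem} in $\Omega_*$, one phase contains an open set whose convex hull is $\Omega_*$. Consequently the other phase contains no cap at all.
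\end{theorem}

One could weaken \eqref{eq:THC} in another way, by asking only that the interface lie in a slab and allowing both caps to belong to the same phase. No dimension-free bound holds for this property either.

\begin{theorem}\label{thm:slab}
Let $b>0$. In every sufficiently large dimension there is a bounded symmetric convex domain in which no minimizer of \eqref{eq:problem} admits two opposite caps, each of relative volume at least $b$ and each contained in a phase.
\end{theorem}

The number $3000$ has not been optimized. We do not decide \eqref{eq:THC} for $3\le n<3000$, nor whether the weaker slab property holds with a constant depending on $n$.

The plan of the construction resembles that of the counterexample of Jiang and Sun \cite{JS} to Wang's uniqueness conjecture for a nonlinear Robin problem. They first find a Lipschitz convex domain on which the equation can be solved exactly, then show that the unexpected solution survives approximation, and smooth the domain with a log-sum-exp defining function. Here rotation invariance plays the part of their conformal invariance, and compactness of minimizers replaces their degree argument. The reduction of the radial planar problem to an ordinary differential equation appears in \cite{KZ}. Realizing a log-concave density by a thin convex body is a classical device, used by de Dios Pont \cite{dDP} to disprove the hot spots conjecture in high dimensions.

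In Section~\ref{sec:explicit} we integrate the Euler--Lagrange equation for the planar marginal of $\Omega_\eps$. A curved solution that reaches the boundary and bisects the mass must cross itself, so the minimizing interface is a closed curve. In Section~\ref{sec:approx} we transfer this to thin convex domains, move all extreme points into one phase by adding variables, and finally smooth the boundary.

\section{A Lipschitz model and its explicit interfaces}\label{sec:explicit}

In this section we identify the planar problem that governs thin convex domains, and solve it far enough to locate its minimizers.

For a bounded convex domain $\Omega\subset\R^n$, let
\[
I_\Omega(v)=\min\big\{P(E;\Omega)/|\Omega|:\ E\subset\Omega,\ |E|=v|\Omega|\big\}.
\]
We use the theorem that $I_\Omega^{n/(n-1)}$ is concave on $[0,1]$. It is due to Kuwert \cite{Kuwert}; see \cite{Milman,RV} for domains without boundary regularity. It gives
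\begin{equation}\label{eq:concave}
I_\Omega(1-v)=I_\Omega(v)\ge(2v)^{1-1/n}I_\Omega(\tfrac12),\qquad0\le v\le\tfrac12.
\end{equation}

Suppose that the projection of $\Omega\subset\R^2\times\R^{n-2}$ to the first factor is $D_R$. The \emph{marginal} of $\Omega$ is
\[
w(x)=\cH^{n-2}(\{y:(x,y)\in\Omega\})/|\Omega|,
\]
a positive continuous probability density on $D_R$. For $A\subset D_R$ write $\widehat A=\{(x,y)\in\Omega:x\in A\}$. Set
\[
\Omega_\eps=\{(x,\eps y):(x,y)\in\Omega\}.
\]
We always pull subsets of $\Omega_\eps$ back to $\Omega$. This preserves relative volumes, caps and convex hulls, and turns $P(\,\cdot\,;\Omega_\eps)/|\Omega_\eps|$ into
\begin{equation}\label{eq:Peps}
\cP_\eps(E)=\frac1{|\Omega|}\int_{\Omega\cap\partial^*E}\sqrt{|\nu_x|^2+\eps^{-2}|\nu_y|^2}\dd\cH^{n-1},
\end{equation}
where $(\nu_x,\nu_y)$ is the unit normal of $E$.

\begin{lemma}\label{lem:thin}
Let $\eps_j\to0$ and let $E_j$ be a minimizer of \eqref{eq:problem} in $\Omega_{\eps_j}$. Along a subsequence, $E_j\to\widehat A$ in $L^1(\Omega)$ for a $w$-minimizer $A$. Moreover $I_{\Omega_\eps}(\frac12)\to I_w(\frac12)>0$ as $\eps\to0$, and
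\begin{equation}\label{eq:strict}
I_w(1-v)=I_w(v)>2v\,I_w(\tfrac12),\qquad0<v<\tfrac12.
\end{equation}
\end{lemma}

\begin{proof}
Since $\cP_\eps(\widehat A)=P_w(A)$ for every $A$, we have $I_{\Omega_\eps}\le I_w$. By \eqref{eq:Peps}, the functions $1_{E_j}$ are bounded in $BV(\Omega)$ and $|D_y1_{E_j}|(\Omega)=O(\eps_j)$. A subsequence converges in $L^1$ to a characteristic function whose $y$-derivatives vanish. The fibers of $\Omega$ are convex, so the limit set is $\widehat A$ for some $A$ of mass $\frac12$. Lower semicontinuity gives
\[
0<P_w(A)\le\liminf_jI_{\Omega_{\eps_j}}(\tfrac12)\le\limsup_jI_{\Omega_{\eps_j}}(\tfrac12)\le I_w(\tfrac12).
\]
This proves both convergence statements. Finally, $I_w(v)\ge(2v)^{1-1/n}I_{\Omega_\eps}(\frac12)$ by \eqref{eq:concave}, and \eqref{eq:strict} follows as $\eps\to0$.
\end{proof}

Now let $h$ be a smooth concave function on $[0,R]$ with $h'(0)<0$ and $h(R)=0$. The domain
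\begin{equation}\label{eq:model}
\Omega=\{(x,y)\in D_R\times\R^m:\ |y|<h(|x|)\}
\end{equation}
is symmetric and convex, and its boundary has an edge over $x=0$. Its marginal $w$ is a constant multiple of $h(r)^m$. Define
\[
T(r)=2\pi\int_r^Rt\,w(t)\dd t,\qquad g(r)=\frac{T(r)}{r\,w(r)}.
\]
Thus $T(r)$ is the mass outside $D_r$. Extending $w$ by zero, we have
\[
g(r)=2\pi\int_0^\infty\Big(1+\frac tr\Big)\frac{w(r+t)}{w(r)}\dd t.
\]
Since $w$ is log-concave, $g$ is strictly decreasing on $(0,R)$.

\begin{lemma}\label{lem:curves}
Let $w$ be the marginal of \eqref{eq:model}. The interface $\Gamma$ of a $w$-minimizer is a connected embedded $C^1$ curve, and one of the following holds.
\begin{enumerate}[(i)]
\item $\Gamma$ is a Jordan curve in $D_R$.
\item After a rotation, $\Gamma=\{\vartheta=\pm\theta(r),\ r_0\le r<R\}$ for some $r_0>0$, where
\begin{equation}\label{eq:explicit}
\theta(r)=\int_{r_0}^r\tan\psi(t)\,\frac{\dd t}t,\qquad\psi(r)=\arcsin\frac{g(r)}{g(r_0)}.
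\end{equation}
In this case
\begin{equation}\label{eq:constraints}
\theta<\pi\ \text{ on }[r_0,R),\qquad\int_{r_0}^RT\dd\theta=\frac\pi2,\qquad T(r_0)\ge\frac12.
\end{equation}
\end{enumerate}
\end{lemma}

\begin{proof}
The density is positive and locally Lipschitz in $D_R$, and smooth away from $0$. By interior regularity for isoperimetric sets with density (\cite[\S3.10]{Morgan}, \cite{CP}), the phases have open representatives whose common boundary $\Gamma$ in $D_R$ is a properly embedded one-dimensional $C^1$ submanifold. Away from $0$ it is smooth and has constant weighted curvature.

If a phase had a component of mass $v\in(0,\frac12)$, then $I_w(\frac12)\ge I_w(v)+I_w(\frac12-v)$, contrary to \eqref{eq:strict}. So both phases are connected. Each component of $\Gamma$ separates the disc, and two components would leave at least three regions. Hence $\Gamma$ is connected.

Parametrize $\Gamma$ by arclength as $X(t)$, and let $J$ be the rotation by $\pi/2$. The Euler--Lagrange equation reads
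\begin{equation}\label{eq:EL}
\frac{\dd}{\dd t}(w\dot X)=\nabla w+2\pi\Lambda\,w\,J\dot X
\end{equation}
for a constant $\Lambda$. Take the cross product with $X$. As $\nabla w$ is radial, we get $\frac{\dd}{\dd t}(wr^2\dot\vartheta)=2\pi\Lambda\,wr\dot r$. Therefore
\begin{equation}\label{eq:integral}
wr^2\dot\vartheta+\Lambda T(r)=c,\qquad\dot r^2+r^2\dot\vartheta^2=1.
\end{equation}
By continuity, $c$ is the same on all of $\Gamma$ even if $\Gamma$ passes through $0$. By uniqueness for \eqref{eq:EL}, $r$ is not constant on any arc unless $\Gamma$ is a circle centered at $0$.

Suppose that $\Gamma$ is not compact. Then $r\to R$ at both ends, and $c=0$ because $w(R)=T(R)=0$. If $\Lambda=0$, then $\Gamma$ is a diameter, which Proposition~\ref{prop:diameter} excludes. So $\Lambda\neq0$ and $r\dot\vartheta=-\Lambda g(r)$. Since $g(r)\to\infty$ as $r\to0$, the minimum $r_0$ of $r$ on $\Gamma$ is positive, and $|\Lambda|g(r_0)=1$. As $g$ is strictly decreasing, $\dot r$ vanishes only where $r=r_0$. This happens at exactly one point, since between two such points $r$ would be constant. Integrating $\dd\vartheta/\dd r$ along the two branches gives \eqref{eq:explicit}.

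The branches do not meet again, so $\theta<\pi$. One phase is $\{r>r_0,\ |\vartheta|<\theta(r)\}$. Hence $T(r_0)\ge\frac12$, and integration by parts gives
\[
\frac12=\int_{r_0}^R2\theta\,r\,w\dd r=\frac1\pi\int_{r_0}^RT\dd\theta.\qedhere
\]
\end{proof}

For the cone $h=1-r$ and large $m$, the conditions \eqref{eq:constraints} are incompatible.

\begin{proposition}\label{prop:closed}
Let $m\ge2998$, and let $w$ be the probability density on $D_1$ proportional to $(1-r)^m$. The interface of every $w$-minimizer is a Jordan curve in $D_1\setminus\{0\}$.
\end{proposition}

\begin{proof}
Assume that case (ii) of Lemma~\ref{lem:curves} occurs. Put $N=m+1$ and use $s=Nr\in(0,N)$ as the variable, with $s_0=Nr_0$. Direct integration shows that
\[
T=\Big(1-\frac sN\Big)^N(1+s),
\]
and that $g$ is a constant multiple of
\[
\gamma(s)=\Big(1-\frac sN\Big)\Big(1+\frac1s\Big),\qquad\gamma'(s)=-\frac1{s^2}-\frac1N.
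\]
With $\kappa=1/\gamma(s_0)$ we have $\sin\psi=\kappa\gamma$. So $\psi$ decreases from $\pi/2$ to $0$ on $[s_0,N]$, and
\begin{equation}\label{eq:differentials}
\dd\theta=\kappa\,\frac\gamma s\,\sec\psi\dd s,\qquad\dd\psi=\kappa\,\gamma'\sec\psi\dd s.
\end{equation}
The function $s\gamma(s)$ increases up to $s_*=(N-1)/2$. Hence $\sin\psi\ge s_0/s$ on $[s_0,s_*]$, that is,
\begin{equation}\label{eq:sec}
\sec\psi\ge\frac s{\sqrt{s^2-s_0^2}},\qquad s_0<s\le s_*.
\end{equation}
At $s=2$ we have $T\le3e^{-2}<\frac12$, so $s_0<2$ by \eqref{eq:constraints}.

\smallskip
\emph{Case 1: $s_0\le\frac14$.} The mass identity in \eqref{eq:constraints} and \eqref{eq:differentials} give
\begin{equation}\label{eq:case1}
\psi(2)\ge\int_{s_0}^2(T\dd\theta+\dd\psi)=\kappa\int_{s_0}^2\frac{q(s)}{s^2}\sec\psi\dd s,
\end{equation}
where
\[
q(s)=\Big(1-\frac sN\Big)^{N+1}(1+s)^2-1-\frac{s^2}N.
\]
We claim that
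\begin{equation}\label{eq:q}
q(s)\ge0.9\,s\Big(1-\frac s2\Big),\qquad0\le s\le2.
\end{equation}
Let $p(s)=(1+s)^2e^{-s}$, so that $p\le4/e<\frac32$. The inequality $(1-s/N)^N\ge e^{-s}(1-s^2/N)$ yields, on $[0,2]$,
\[
q(s)\ge p(s)\Big(1-\frac{3s}N\Big)-1-\frac{2s}N\ge p(s)-1-\frac s{100}.
\]
For $0.9\le\lambda\le0.94$ set $\varphi_\lambda(s)=p(s)-1-\lambda s(1-s/2)$. Then
\[
\varphi_\lambda'(s)=(1-s)\big((1+s)e^{-s}-\lambda\big).
\]
The second factor decreases and changes sign in $(0,1)$. So $\varphi_\lambda$ first increases and then decreases on $[0,1]$, and it increases on $[1,2]$. Also $\varphi_\lambda(0)=0$ and $\varphi_\lambda(1)=4/e-1-\lambda/2>0$. On $[0,1]$ we obtain
\[
\varphi_{0.9}(s)=\varphi_{0.94}(s)+0.04\,s(1-s/2)\ge0.02\,s,
\]
and on $[1,2]$ we obtain $\varphi_{0.9}\ge\varphi_{0.9}(1)>0.02$. Thus $\varphi_{0.9}(s)\ge s/100$ on $[0,2]$, which proves \eqref{eq:q}.

By \eqref{eq:sec}, \eqref{eq:case1} and \eqref{eq:q},
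\[
\frac{\psi(2)}\kappa\ge0.9\int_{s_0}^2\frac{1-s/2}{\sqrt{s^2-s_0^2}}\dd s\ge0.9\,(\arccosh8-1)>1.59.
\]
On the other hand, $\kappa\le1/\gamma(\frac14)<0.201$ and $\sin\psi(2)<\frac32\kappa<0.302$. Hence
\[
\frac{\psi(2)}\kappa\le\frac{\tan\psi(2)}\kappa\le\frac{1.5}{\sqrt{1-0.302^2}}<1.58,
\]
a contradiction.

\smallskip
\emph{Case 2: $\frac14<s_0<2$.} Let $\Theta$ be the limit of $\theta$ as $s\to N$. Adding the two formulas in \eqref{eq:differentials}, we find
\[
\Theta-\frac\pi2=\kappa\int_{s_0}^NF\sec\psi\dd s,\qquad F(s)=\frac{1-1/N}s-\frac2N.
\]
The function $F$ is positive before $s_*$ and negative after it, while $\sec\psi$ is decreasing and at least $1$. Since $\int_{N/10}^NF\dd s=(1-\frac1N)\log10-1.8>0$, it follows that
\[
\int_{N/10}^NF\sec\psi\dd s\ge\sec\psi(s_*)\int_{N/10}^NF\dd s\ge\Big(1-\frac1N\Big)\log10-1.8.
\]
By \eqref{eq:sec},
\[
\int_{s_0}^{N/10}F\sec\psi\dd s\ge\Big(1-\frac1N\Big)\arccosh\frac N{10s_0}-0.2.
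\]
Now use $\arccosh t\ge\log(1.99\,t)$ for $t\ge10$, together with $\kappa\ge s_0/(1+s_0)$ and $N\ge2999$. We get
\[
\Theta-\frac\pi2\ge\kappa\Big(0.999\log\frac{5968}{s_0}-2\Big)\ge\frac{s_0}{1+s_0}\,(6.6-\log s_0).
\]
The last expression increases on $[\frac14,2]$, and its value at $\frac14$ exceeds $1.59>\pi/2$. So $\Theta>\pi$, which contradicts \eqref{eq:constraints}.

\smallskip
Thus $\Gamma$ is a Jordan curve. Suppose that $0\in\Gamma$. Then $c=\Lambda$ in \eqref{eq:integral}, and so
\[
|r\dot\vartheta|=2\pi|\Lambda|\,r\int_0^1u\Big(\frac{1-ur}{1-r}\Big)^m\dd u.
\]
The integral increases with $r$, and $|r\dot\vartheta|=1$ where $r$ attains its maximum $r_1<1$. Hence $|r\dot\vartheta|\le r/r_1$ on $\Gamma\setminus\{0\}$. As in Lemma~\ref{lem:curves}, $\Gamma$ consists of two arcs from $0$ to its farthest point, with $r$ monotone on each. Each arc sweeps a polar angle of at most
\[
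\int_0^{r_1}\frac{\dd r}{\sqrt{r_1^2-r^2}}=\frac\pi2.
\]
So $\Gamma$ lies in one half of $\overline{D_{r_1}}$, and the phase it encloses has mass less than $\frac12$. This contradiction completes the proof.
\end{proof}

For Theorem~\ref{thm:slab} we need a second choice of $h$, whose marginal is a Gaussian with a weak conical point.

\begin{proposition}\label{prop:strip}
Let $M>0$. There is $\alpha\in(0,1)$ such that the following holds for all large $m$. If $w$ is the marginal of \eqref{eq:model} with
\begin{equation}\label{eq:h}
h(r)=1-\frac1m\Big(\alpha r+\frac{r^2}2\Big),
\end{equation}
then the interface of a $w$-minimizer lies in no strip $\Sigma_e=\{|e\cdot x|\le M\}$ with $|e|=1$.
\end{proposition}

\begin{proof}
As $\alpha\to0$ and $m\to\infty$, the density $w$ converges locally uniformly to the standard Gaussian density, and it is dominated by a multiple of it. Compare with a half-disc and use compactness in $BV_{\rm loc}$. Every sequence of minimizers then subconverges in $L^1_{\rm loc}$ to a set of Gaussian measure $\frac12$ and Gaussian perimeter at most $(2\pi)^{-1/2}$. Half-spaces are the only equality cases in the Gaussian isoperimetric inequality (\cite{CK}), so this set is a half-plane bounded by a line through $0$. It contains half the area of $D_{2M}\setminus\Sigma_e$ for every $e$. We may therefore fix $\alpha$ so that, for all large $m$,
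\begin{equation}\label{eq:meet}
\text{both phases of every $w$-minimizer meet $D_{2M}\setminus\Sigma_e$, for every $e$.}
\end{equation}

Suppose that $\Gamma\subset\Sigma_e$. In case (i) of Lemma~\ref{lem:curves}, the enclosed phase lies in $\Sigma_e$, contrary to \eqref{eq:meet}. Consider case (ii). Below, the constants $c_i>0$ do not depend on $m$.

As $m\to\infty$, the profile $w(r)$ converges in $C^1_{\rm loc}[0,\infty)$ to a multiple of $e^{-\alpha r-r^2/2}$. So \eqref{eq:gap} holds with a fixed $c_1$. The weighted length of $\Gamma$ is at least $2\int_{r_0}^Rw\dd r$, and hence $r_0\ge c_2$. For large $m$ we also have $T(2)<\frac12$, so $r_0<2$. Then \eqref{eq:explicit} gives $\theta'\ge g(3)/(3g(c_2))\ge c_3$ on $[2,3]$. By \eqref{eq:constraints},
\[
\lim_{r\to R}\theta(r)-\frac\pi2=\int_{r_0}^R(1-T)\dd\theta\ge\frac{c_3}2.
\]
Since $R\to\infty$ and $\theta<\pi$, for large $m$ there is $\rho\in(2M,R)$ with $\rho\cos\theta(\rho)<-2M$.

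Let $U$ be the part in $D_\rho$ of the phase containing $0$. It is bounded by an arc of $\Gamma$ and by a circular arc on which $x_1<-2M$. The vertical line through any point of $U\cap D_{2M}$ therefore meets $\Gamma$ on both sides of that point. So $U\cap D_{2M}\subset\Sigma_e$, again contrary to \eqref{eq:meet}.
\end{proof}

\section{Minimizers in approximating convex domains}\label{sec:approx}

Convergence in $L^1$ does not by itself rule out small caps. We first show that a phase which is absent from a region in the limit is already absent from it for small $\eps$.

\begin{lemma}\label{lem:clean}
In the setting of Lemma~\ref{lem:thin}, suppose that $E_j\to\widehat A$. Let $d(x)=|x|$ or $d(x)=\dist(x,\partial D_R)$, and let $0<a<R$. If $A\cap\{d<a\}$ is a null set, then $E_j\cap\{d<a/2\}$ is a null set for all large $j$. The same holds for the complementary phases.
\end{lemma}

\begin{proof}
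Put $I_j=I_{\Omega_{\eps_j}}(\frac12)$ and $v(t)=|E_j\cap\{d<t\}|/|\Omega|$. Then $v(a)\to0$ as $j\to\infty$, so we may assume $2v(a)\le2^{-n}$. Cut $E_j$ along the hypersurface $\{d=t\}$. Its normal has no $y$-component, so the coarea formula gives, for almost every $t\in(0,a)$,
\[
\cP_{\eps_j}(E_j\cap\{d<t\})+\cP_{\eps_j}(E_j\cap\{d>t\})=I_j+2v'(t).
\]
By \eqref{eq:concave}, the left side is at least $I_j\big((2v)^{1-1/n}+1-2v\big)$. Hence
\[
2v'\ge I_j\big((2v)^{1-1/n}-2v\big)\ge\tfrac12I_j\,(2v)^{1-1/n}.
\]
If $v(a/2)>0$, integration over $(a/2,a)$ yields $(2v(a))^{1/n}\ge aI_j/(4n)$. This is impossible for large $j$, because $I_j\to I_w(\frac12)>0$. The last assertion follows since $\Omega\setminus E_j$ is also a minimizer.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
Let $\Omega=\{|x|+|y|<1\}\subset\R^2\times\R^{n-2}$. Its marginal is the density of Proposition~\ref{prop:closed}, with $m=n-2$. Suppose that for some $\eps_j\to0$ there are minimizers $E_j$ having opposite caps in different phases. By Lemma~\ref{lem:thin} we may assume $E_j\to\widehat A$ for a $w$-minimizer $A$.

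By Proposition~\ref{prop:closed} there is $a>0$ such that each of the connected sets $D_a$ and $D_1\setminus\overline{D_{1-a}}$ lies in a single phase of $A$. By Lemma~\ref{lem:clean}, for large $j$ each of the sets
\[
U_0=\Omega\cap\{|x|<a/2\},\qquad U_1=\Omega\cap\{|x|>1-a/2\}
\]
lies in a single phase of $E_j$.

A linear function $\ell$ attains its maximum over $\overline\Omega$ at an extreme point, and its minimum at the antipodal point. Every extreme point has $x=0$ or $|x|=1$. So two opposite caps defined by $\ell$ either both meet $U_0$ or both meet $U_1$. All these sets are open, so the caps cannot lie in different phases. This is a contradiction.
\end{proof}

The domain just used has extreme points over $x=0$. To prove Theorem~\ref{thm:hull} we turn each of them into the midpoint of a segment in a new direction, much as in the Lawrence construction for polytopes. We then add variables that concentrate the volume near these midpoints.

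Fix $m=2998$ and a unit vector $\xi\in\R^2$. For $z\in\R^k$ write $\sigma=z_1+\dots+z_k$ and $\|z\|_1=\sum_i|z_i|$. Let $Q_k$ be the interior of the symmetric convex body
\[
\overline{Q_k}=\Big\{(x,y,z)\in\R^2\times\R^m\times\R^k:\ \|z\|_1\le1,\ \ |x-\sigma\xi|+\max\{|\sigma|,|y|\}\le1\Big\}.
\]
Its projection to the $x$-plane is $D_1$. We denote its marginal by $w_k$.

\begin{proposition}\label{prop:Qk}
The domains $Q_k$ have the following properties.
\begin{enumerate}[(i)]
\item $\overline{Q_k}$ is the convex hull of $\overline{Q_k}\cap\{|x|=1\}$.
\item For all large $k$, every $w_k$-minimizer has a phase contained in $D_t$ for some $t<1$.
\end{enumerate}
\end{proposition}

\begin{proof}
Let $(x,y,z)\in\overline{Q_k}$ and $t=\max\{|\sigma|,|y|\}$. Write $x-\sigma\xi=(1-t)u$ and $y=t\eta$ with $|u|,|\eta|\le1$. The ball $\{\|z\|_1\le1\}$ is the convex hull of $\Delta\cup(-\Delta)$, where $\Delta=\{z_i\ge0,\ \sigma=1\}$. Hence $z=\frac{1+\sigma}2z_+-\frac{1-\sigma}2z_-$ with $z_\pm\in\Delta$, and
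\[
(x,y,z)=(1-t)\Big(u,0,\frac{z_+-z_-}2\Big)+\frac{t+\sigma}2\,(\xi,\eta,z_+)+\frac{t-\sigma}2\,(-\xi,\eta,-z_-).
\]
This is a convex combination of three points of $\overline{Q_k}$. The last two lie over the unit circle. The first stays in $\overline{Q_k}$ when $u$ is replaced by any unit vector, so it lies in the hull of such points. This proves (i).

Up to normalization, $w_k(x)$ is the average over $\{\|z\|_1\le1\}$ of
\[
(1-|x-\sigma\xi|)^m\,1_{\{|x-\sigma\xi|<1-|\sigma|\}}.
\]
For $x\in D_1$ this differs from $(1-|x|)^m$ by at most $m|\sigma|$; note that $1-|x|\le2|\sigma|$ when the indicator vanishes. The average of $\sigma^2$ is $2k/((k+1)(k+2))$. Hence $w_k$ converges uniformly to the density $w$ of Proposition~\ref{prop:closed}.

A fixed $w$-minimizer has an interface of finite length, and its $w_k$-mass tends to $\frac12$. Applying \eqref{eq:strict} to $w_k$, we get $\limsup_kI_{w_k}(\frac12)\le I_w(\frac12)$.

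Suppose that (ii) fails for $w_k$-minimizers $A_k$ along a sequence $k\to\infty$. By compactness and lower semicontinuity, a subsequence converges in $L^1(D_1)$ to a $w$-minimizer $A$, and $P_{w_k}(A_k)\to P_w(A)$. Exchanging the phases if necessary, we have $\overline A\subset D_\rho$ for some $\rho<1$. Lower semicontinuity in $D_\rho$ then shows that the weighted perimeter of $A_k$ outside $D_\rho$ tends to zero. Thus both the area and the Euclidean perimeter of $A_k$ in the annulus $\{\rho<r<(1+\rho)/2\}$ tend to zero.

Slice this annulus by the circles $\{r=t\}$. The radii whose slice of $A_k$ is neither null nor full form a set of measure at most that perimeter. The radii with a full slice form a set of measure at most the area divided by $2\pi\rho$. So for large $k$ the slice is null for a set of radii of positive measure. For almost every such $t$,
\[
I_{w_k}(\tfrac12)=P_{w_k}(A_k\cap D_t)+P_{w_k}(A_k\setminus D_t).
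\]
By \eqref{eq:strict} one of the two pieces is null. The inner piece has mass close to $\frac12$, so $A_k\subset D_t$, a contradiction.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:hull}]
Let $n=3000+k$ with $k$ as in Proposition~\ref{prop:Qk}(ii). Apply Lemmas~\ref{lem:thin} and~\ref{lem:clean} to $\Omega=Q_k$, with $(y,z)$ as the fiber variable. Every sequence of minimizers in $\Omega_{\eps_j}$, $\eps_j\to0$, has a subsequence along which one phase contains a set
\[
U=Q_k\cap\{|x|>\rho\},\qquad\rho<1.
\]
Hence, for small $\eps$, every minimizer in $\Omega_*=\Omega_\eps$ has a phase containing a set of this form.

The closure of $U$ contains $\overline{Q_k}\cap\{|x|=1\}$. By Proposition~\ref{prop:Qk}(i), the convex hull of $U$ is dense in $Q_k$. It is also open and convex, so it equals $Q_k$. In particular every cap meets $U$, and no cap lies in the other phase.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:slab}]
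Take $M=2/\sqrt b$ in Proposition~\ref{prop:strip}, and let $\Omega$ be given by \eqref{eq:model} and \eqref{eq:h}. For all large $m$ we also have $m\ge8/b$, $h(2)\ge\frac12$, $T(2)<\frac12$ and $\int x_1^2w\le2$. We claim that $\Omega_\eps$ has the required property for small $\eps$.

If not, Lemma~\ref{lem:thin} and a passage to the limit give a $w$-minimizer $A$ and opposite caps $\{\ell>t_+\}$, $\{\ell<t_-\}$ of $\Omega$, each of relative volume at least $b$ and each contained in a phase of $\widehat A$. These open caps miss $\widehat\Gamma$, where $\Gamma$ is the interface of $A$. Write $\ell=e\cdot x+f\cdot y$ and $t=\max\{t_+,-t_-\}$. Then
\[
|e\cdot x|+|f|\,h(|x|)\le t\qquad\text{for all }x\in\Gamma.
\]
The disc $D_2$ has mass greater than $\frac12$, so it meets $\Gamma$. Hence $|f|\le2t$.

By symmetry, $\{\ell>t\}$ has relative volume at least $b$. Chebyshev's inequality gives
\[
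bt^2\le\frac1{|\Omega|}\int_\Omega\ell^2\le2|e|^2+\frac{|f|^2}m\le2|e|^2+\frac b2\,t^2.
\]
So $t\le M|e|$, and $e\ne0$ because $\ell\ne0$. Thus $\Gamma\subset\Sigma_{e/|e|}$, which contradicts Proposition~\ref{prop:strip}.
\end{proof}

It remains to smooth the boundary, for which we use an integral version of the log-sum-exp function in \cite{JS}. Fix a domain $K=\Omega_\eps$ given by Theorem~\ref{thm:main}, and let $K^\circ$ be its polar body. For $\tau>0$ define
\[
G_\tau(p)=\tau\log\Big(\frac1{|K^\circ|}\int_{K^\circ}e^{p\cdot\zeta/\tau}\dd\zeta\Big),\qquad K^\tau=\{p\in\R^n:G_\tau(p)<1\}.
\]
The function $G_\tau$ is even and real analytic, and $G_\tau(0)=0$. Its Hessian is $\tau^{-1}$ times the covariance matrix of a positive density on $K^\circ$, so it is positive definite. Moreover $G_\tau$ is bounded above by the Minkowski functional of $K$, and converges to it locally uniformly as $\tau\to0$. Hence $K^\tau$ is a symmetric convex domain with real-analytic boundary and positive principal curvatures, and
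\[
K\subset K^\tau\subset\lambda_\tau K,\qquad\lambda_\tau\to1.
\]

If $E$ is a minimizer in $K$, then $\lambda_\tau E\cap K^\tau$ has perimeter at most $\lambda_\tau^{n-1}P(E;K)$ relative to $K^\tau$, and its relative volume tends to $\frac12$. By \eqref{eq:concave},
\[
\limsup_{\tau\to0}I_{K^\tau}(\tfrac12)\le I_K(\tfrac12).
\]
Fix $b>0$, and suppose that for some $\tau_j\to0$ there are minimizers $E_j$ in $K^{\tau_j}$ satisfying \eqref{eq:THC} with half-spaces $H_j$. Along a subsequence the $H_j$ converge to a half-space $H$. By the last inequality and lower semicontinuity, the sets $E_j\cap K$ subconverge in $L^1$ to a minimizer in $K$. This minimizer satisfies \eqref{eq:THC} with $H$, contrary to Theorem~\ref{thm:main}. So $K^\tau$ has the required property for small $\tau$, and Corollary~\ref{cor:smooth} is proved.

\end{document}
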